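\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\CS}{\mathcal S}
\newcommand{\pp}{\mathfrak p}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Eisenstein series of weight one]{Eisenstein series of weight one and modular forms in arbitrary characteristic}
\author{Claude}
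\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $N\ge3$ every modular form of weight $\ge2$ on $\Gamma(N)$ over a $\Z[1/N,\zeta_N]$-algebra is a polynomial in Eisenstein series of weight one. This was known over $\C$ by a theorem of Khuri-Makdisi; our result covers every characteristic prime to $N$, including $2$ and $3$.
\end{abstract}

\maketitle

\section{Generators}

This section contains the theorem and its proof, which rests on a count of intersection points of geodesics on the modular curve. Consequences for the equations of modular curves and for Fourier coefficients are drawn in Section 2.

\subsection{Division values}

Fix $N\ge3$ and put $\Gamma=\Gamma(N)$, $\zeta_N=\exp(2\pi i/N)$, $q=\exp(2\pi i\tau/N)$, $\La=\Z[1/N]$, $\OO=\La[\zeta_N]$. Let $\MM_k$ (resp.\ $\CS_k$) be the module of modular (resp.\ cusp) forms of weight $k$ on $\Gamma$ whose $q$-expansion lies in $\OO[[q]]$.

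We use the following standard facts (see \cite{DR}, \cite{Ka}). The modular curve $X=X(N)$ is smooth and projective over $\OO$, with geometrically connected fibers. Its divisor of cusps $C$ consists of at least $4$ disjoint sections; we set $Y=X-C$. The Hodge bundle $\om$ has positive degree and $\om^2\simeq\Omega^1_X(C)$. By the $q$-expansion principle $\MM_k=H^0(X,\om^k)$, and a form over a residue field of $\OO$ is determined by its $q$-expansion. For $k\ge2$ and any $\OO$-algebra $R$ one has $H^0(X_R,\om^k)=\MM_k\otimes R$.

Let $\zeta$ and $\wp$ be the Weierstrass functions of the lattice $\Z+\Z\tau$, and let $\eta_1,\eta_2$ be the quasi-periods of $\zeta$ along $1$ and $\tau$. For a nonzero $P=(a,\beta)\in(\Z/N)^2$ put $\xi=(a\tau+\beta)/N$ and
$$z_P=-\frac1{2\pi i}\Bigl(\zeta(\xi)-\frac{\beta\eta_1+a\eta_2}{N}\Bigr),\qquad
x_P=\frac{\wp(\xi)}{(2\pi i)^2},\qquad y_P=\frac{\wp'(\xi)}{2(2\pi i)^3}.$$
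We also set $z_0=0$. Hecke's division values $z_P$ span the space of Eisenstein series of weight one on $\Gamma$ (see \cite{H}). Let $D$ be their $\OO$-span, and let $E\subset\MM_1$ be the module of all Eisenstein series of weight one with coefficients in $\OO$. We write $E^k$ for the $\OO$-span of the products of $k$ elements of $E$, and similarly for other products of modules.

\begin{thm}\label{main}
For every $k\ge2$ one has
$$\MM_k=E^k.$$
Hence the map $\operatorname{Sym}^k(E\otimes R)\to H^0(X_R,\om^k)$ is surjective for every $\OO$-algebra $R$. Furthermore, $\MM_2\subset D^2$, and $\MM_k[1/6]=D^k[1/6]$ for $k\ge2$.
\end{thm}

The ring generated by the $z_P$ was constructed by Khuri-Makdisi \cite{KM} over any field containing the $N$-th roots of unity in which $6N\neq0$. His main theorem (\cite[Thm.~5.1]{KM}) says that over $\C$ it contains all forms of weight $\ge2$. The proof uses the Rankin--Selberg method and non-vanishing of $L$-functions, and he singles it out as the analytic step in a theory which otherwise largely works over such fields. For a given $N$ it implies the same statement in characteristic $p$ outside an unspecified finite set of primes. Theorem \ref{main} shows that there are no exceptional primes.

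Let $\saw t=\{t\}-\frac12$ for $t\notin\Z$ and $\saw t=0$ for $t\in\Z$, and let $B(t)=\{t\}^2-\{t\}+\frac16$. Let $\de$ be the characteristic function of $0\in\Z/N$. For $a,b\in\Z/N$ we define (cf.\ \cite{Bru})
\begin{align*}
G_{a,b}&=-\de(b)\saw{a/N}-\de(a)\saw{b/N}+\sum\sgn(m)\,q^{mn},\\
W_{a,b}&=-\de(b)\tfrac N2B(a/N)+\sum|m|\,q^{mn},
\end{align*}
where the sums are over the integers $m\equiv a$, $n\equiv b$ with $mn>0$. Thus
\begin{equation}\label{par}
G_{a,b}=G_{b,a}=-G_{-a,-b},\qquad W_{a,b}=W_{-a,-b}.
\end{equation}
The Fourier expansion of $\zeta$ gives $z_{(a,\beta)}=\sum_b\zeta_N^{\beta b}G_{a,b}$, so the $G_{a,b}$ also span $D$. We set
$$w_{(a,\beta)}=\frac1N\sum_b\zeta_N^{\beta b}W_{a,b},\qquad \pa=\frac1{2\pi i}\frac d{d\tau}.$$
Note that $w_0=-E_2/12$, where $E_2$ is the normalized quasi-modular Eisenstein series of level one. For $P\ne0$ one has
\begin{equation}\label{heat}
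2w_P=x_P-z_P^2,\qquad \pa z_P=y_P-z_P(x_P+w_0).
\end{equation}
Indeed, by the product formula for the odd theta-function $\theta_{11}$,
$$w_P=-\pa\log\bigl(\exp(\pi i a^2\tau/N^2)\,\theta_{11}(\xi,\tau)/\eta(\tau)\bigr),$$
where $\eta$ is the Dedekind function. The first identity now follows from the heat equation and the formulas $-2\pi iz_P=(\log\theta_{11})'(\xi)+2\pi ia/N$, $(\log\theta_{11})''=-\wp-\eta_1$, $\eta_1=\pi^2E_2/3$. It is valid for real $\beta$, and its derivative in $\beta$ is the second identity.

When $P$, $Q$, $P+Q$ are nonzero, the classical addition theorem says that the slope $s=z_P+z_Q-z_{P+Q}$ satisfies
\begin{equation}\label{add}
s^2=x_P+x_Q+x_{P+Q},\qquad y_P-y_Q=s\,(x_P-x_Q).
\end{equation}

Put $w=w_{(0,1)}$, $y=y_{(0,1)}$ and
$$L_2=D^2+\OO w,\qquad L_3=DL_2+\OO y.$$
These modules consist of modular forms of weights $2$ and $3$, whose coefficients may have denominators at $2$ and $3$.

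\begin{lem}\label{L}
{\rm(a)} One has $3w\in D^2$ and $2y\in DL_2$. For $P\ne0$ one has $w_P,x_P\in L_2$ and $y_P\in L_3$.

\noindent
{\rm(b)} One has $L_2\cap\MM_2\subset E^2\cap D^2$. If $\MM_2=E^2$, then $L_3\cap\MM_3\subset E^3$.
\end{lem}

\begin{proof}
(a) Let $\bar w_P$ be the class of $w_P$ modulo $D^2$. By \eqref{heat} and \eqref{add},
$$\bar w_P+\bar w_Q+\bar w_{P+Q}=0\qquad\text{if }P,\,Q,\,P+Q\neq0.$$
Since $\bar w$ is even, $\bar w_{P+Q}=\bar w_{P-Q}$ whenever $P,Q,P\pm Q\neq0$. Therefore, for $P\ne0$ the class $\bar w_P$ depends only on $P$ modulo $2(\Z/N)^2$. For odd $N$ this means that it is constant. For even $N$ let $c_0$ be its value on the trivial coset and $c_1,c_2,c_3$ its values on the other three. Then $c_1+c_2+c_3=0$, and taking $P=Q$ of order $N$ we get $2c_i+c_0=0$ for $i=1,2,3$. As $2$ is now invertible, the four values coincide. In both cases the common value is killed by $3$.

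Thus $w_P\in L_2$, and $x_P\in L_2$ by \eqref{heat}. By \eqref{add}, $y_P\equiv y_Q$ modulo $DL_2$ for $Q\ne\pm P$. Comparing $P$ and $-P$ with a third point we see that all the $y_P$ are congruent. Since $y_{-P}=-y_P$, we get $2y\in DL_2$.

(b) Let $f\in L_k\cap\MM_k$. We localize at a prime of $\OO$ with residue characteristic $p$; then $p$ is a uniformizer. For $p\ne2$ we have $D\subset E$, and for $p\neq3$ we have $L_2=D^2$. Together with (a) this settles the case $p\ge5$.

Let $p=3$. Then $f=r+ew$ with $r\in D^k$ and $e\in D^{k-2}$. The series $3w$ is congruent modulo $3$ to the unit $-1/4$, so $e\equiv0 \pmod 3$. Hence $e/3\in E^{k-2}$ and $ew=(e/3)(3w)\in E^{k-2}D^2$, as required.

Let $p=2$. Put $g=G_{1,0}$ and $h=2g$. Then $h\in E$, $h\equiv1\pmod2$ and $D\subset E+\OO g$. So
$$f=\sum_{i=0}^jg^ir_{k-i}+\epsilon y,\qquad r_i\in E^i,$$
where $j\le k$ and $\epsilon$ is a scalar, which is zero if $k=2$. Suppose that $j\ge2$, or that $j=1$ and $\epsilon=0$. Reducing $2^jf$ modulo $2$ we find that $r_{k-j}/2$ has integral coefficients. It therefore lies in $E^{k-j}$ (for $k-j=2$ this is our hypothesis). Since $g^jr_{k-j}=g^{j-1}\cdot h\,r_{k-j}/2$, we can decrease $j$.

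It remains to remove $\epsilon$ when $k=3$ and $j\le1$. In this case $hr_2+\epsilon\cdot2y\equiv0\pmod 2$. The reduction of $h$ is the Hasse invariant, which vanishes at the supersingular points. On the other hand, $2y$ is the value of the second division polynomial at a point of order $N\ge3$, so it has no zeros on $Y$. Hence $2$ divides $\epsilon$, and by (a) we can rewrite $f$ with $\epsilon=0$.
\end{proof}

\subsection{Intersection numbers}

In this and the next subsection $k$ is $2$ or $3$, and homology refers to complex points. For $k=2$ let $V=\La$, with trivial action of matrices and $\langle u,v\rangle=uv$. For $k=3$ let $V=\La^2$, with the standard action and $\langle u,v\rangle=u_1v_2-u_2v_1$. We regard $V$ as a local system on $Y$. By a \emph{loop} we mean a small circle around a cusp with a monodromy invariant coefficient.

Let $I$ be the geodesic from $0$ to $i\infty$. We fix signs so that $I\cdot I'=1$ when $I'$ crosses $I$ from left to right. A class $\ga\in H_1(Y,V)$ lifts to a $\Gamma$-invariant cycle in the upper half-plane. For $v\in V$ and an integer matrix $M$ with $\det M>0$, let $\ga(M,v)$ be the intersection number of this cycle with $MI\otimes Mv$, the coefficients being paired by $\langle\ ,\ \rangle$. It depends only on $\ga$, $v$ and $\Gamma M$, because $MI$ maps properly to $Y$. For any $2\times2$ matrix $A$ over $\Z/N$ let $\Delta(A)$ be the set of such $M$ with $M\equiv A$, and put
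$$\Theta(\ga,A,v)=\sum_{M\in\Gamma\backslash\Delta(A)}\ga(M,v)\,q^{\det M}.$$

\begin{prop}\label{int}
Let $\ga\in H_1(Y,V)$.

\noindent
{\rm(a)} If $k=2$, then up to an additive constant every series $\Theta(\ga,A,v)$ is a $\La$-linear combination of the series $G_{a,b}G_{c,d}$ and $W_{a,b}$.

\noindent
{\rm(b)} If $k=3$, there is a rational combination of loops $\ell$ such that up to an additive constant every series $\Theta(\ga-\ell,A,v)$ is a $\La$-linear combination of the series $G_{a,b}W_{c,d}$ and $\pa G_{a,b}$.
\end{prop}

\begin{proof}
For $A=\mat abcd$ and $u,v\in V$ define
$$\Pi(A,u,v)=uv\,G_{a,d}\,G_{c,-b}$$
if $k=2$, and
$$\Pi(A,u,v)=G_{a,d}\,(u_1v_1W_{c,-b}+u_2v_2W_{-b,c})+(u_1v_2W_{d,a}-u_2v_1W_{a,d})\,G_{c,-b}$$
if $k=3$. Multiplying out we get
$$\Pi=\mathrm{const}+\Pi^++\Pi^a+\Pi^b+\Pi^c+\Pi^d.$$
Here $\Pi^+$ comes from the non-constant parts of both factors, while $\Pi^c$ collects the non-constant terms containing $\de(c)$, and likewise for $a,b,d$. Let $\sigma=\mat0{-1}10$ and $u^*=-\sigma^{-1}u$. From \eqref{par} one checks that
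\begin{equation}\label{sym}
\begin{gathered}
\Pi^a(A,u,v)=\Pi^c(\sigma^{-1}A,u^*,v),\qquad \Pi^d(A,u,v)=\Pi^c(A\sigma,u,v^*),\\
\Pi^b(A,u,v)=\Pi^c(\sigma^{-1}A\sigma,u^*,v^*).
\end{gathered}
\end{equation}

If small horoballs around the cusps are removed, the Farey triangles become hexagons forming a cell decomposition. So $\ga$ is represented by a finite sum of truncated edges $g_iI\otimes g_iu_i$, with $g_i\in SL_2(\Z)$ and $u_i\in V$, together with a chain on the horocycles. Since $\sigma$ reverses $I$, we have $gI\otimes gu=g\sigma I\otimes g\sigma u^*$. We call $(g_i,u_i)$ and $(g_i\sigma,u_i^*)$ the \emph{ends} of the $i$-th edge; an end $(g,u)$ lies at the cusp $g\infty$. In the same way $MI\otimes Mv$ has the ends $(M,v)$ and $(M\sigma,v^*)$. When computing $\ga(M,v)$ we can take the horoballs so small that $MI$ meets only the two at its ends. If $MI$ is itself a Farey edge, we push it off to each side and take the mean of the two results.

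First we count the crossings with the edges. Those with the $\Gamma$-translates of $g_iI$ correspond to the matrices $M=\mat mr{r'}n\in\Delta(g_i^{-1}A)$ such that $MI$ crosses $I$. Since $\det M>0$, this happens exactly when $mn>0$ and $rr'<0$, and the crossing contributes
$$\sgn(m)\sgn(r')\,\langle u_i,Mv\rangle\,q^{mn-rr'}.$$
The sum of these terms is $\Pi^+(g_i^{-1}A,u_i,v)$.

Next we describe the horocyclic part of $\ga$ at a cusp, which we move to $\infty$ by an element of $SL_2(\Z)$. Orient the horocycle by $t=\operatorname{Re}\tau$ and put $U^t=\mat1t01$. The chain is given by a $V$-valued step function $F(t)$ with $F(t+N)=U^NF(t)$. At a jump we give $F$ the mean of its one-sided limits. Since $\ga$ is a cycle, the jump at an integer $j$ is the total coefficient of the upward vertical edge over $j$. For $u\in V$ set
$$\varphi_u(t)=\begin{cases}-\saw{t/N}\,u,&k=2,\\[2pt]
-\saw{t/N}\,u+\frac N2B(t/N)\,(u_2,0),&k=3,\end{cases}$$
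and $F_u(t)=U^t\varphi_u(t)$. Then $F_u(t+N)=U^NF_u(t)$, the jump of $F_u$ at $0$ is $u$, and $F_u'(t)=-U^tu/N$ for $t\notin N\Z$.

The ends at our cusp have representatives $(g,u)$ with $g=\pm U^j$. Let $F^0$ be the sum of the functions $gF_u(t-j)$ over these ends. Then $F-F^0$ is continuous, with derivative $U^ts/N$ for some $s\in V$. So $U^{-t}(F-F^0)$ is a periodic polynomial, and
$$F(t)=F^0(t)+U^t\rho,\qquad\rho\in V\otimes\Q.$$
If $k=2$, differentiation gives $s=\sum u=0$. For a fixed $t\notin\Z$ the numbers $\saw{(t-j)/N}$ are congruent to one another modulo $\La$, so $\rho\in\La$. If $k=3$, differentiation gives $\rho_2=s_1/N\in\La$, and the constant function $(\rho_1,0)$ represents a rational multiple of a loop. We define $\ell$ as the sum of these multiples over all cusps. After subtracting $\ell$ we have $\rho=(0,\rho_2)$.

Now let $\varphi$ be any $N$-periodic function. We pair the function $U^t\varphi(t)$ on the horocycle at $\infty$ with the ends $(M,v)$, $M\in\Gamma\backslash\Delta(A)$, lying at this cusp. These ends are given by the matrices $\mat mr0n\equiv A$, with $r$ taken modulo $Nn$, and meet the horocycle at $t=r/n$. Their total contribution is
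\begin{equation}\label{cap}
-\de(c)\sum_{\substack{m\equiv a,\ n\equiv d\\ mn>0}}q^{mn}\sum_{\substack{r\bmod Nn\\ r\equiv b}}\bigl\langle\varphi(r/n),\diag(m,n)v\bigr\rangle.
\end{equation}
By the distribution relations
$$\sum_r\saw{r/Nn}=\sgn(n)\saw{b/N},\qquad\sum_rB(r/Nn)=B(b/N)/|n|,$$
the expression \eqref{cap} for $\varphi=\varphi_u$ equals $\Pi^c(A,u,v)$. So an end $(g,u)$ of $\ga$ contributes $\Pi^c(g^{-1}A,u,v)$ against the ends $(M,v)$, and $\Pi^c(g^{-1}A\sigma,u,v^*)$ against the ends $(M\sigma,v^*)$. By \eqref{sym}, the edges and the functions $F^0$ together contribute $\sum_i\Pi(g_i^{-1}A,u_i,v)$, up to a constant.

The remaining terms have the form \eqref{cap} with $\varphi=\rho$, for various $A$ and $v$. For $k=2$ such a term is $-\de(c)\rho v\,W_{d,a}$ up to a constant. For $k=3$ it is $\de(c)\rho_2v_1N\,\pa G_{a,d}$.
\end{proof}

\subsection{Hecke operators}

For $n\ge1$ let $\Delta_n$ be the set of integer matrices of determinant $n$ congruent to $\diag(1,n)$ modulo $N$. We set
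$$f|T_n=\sum_{M=\mat abcd\in\Gamma\backslash\Delta_n}n^{k-1}(c\tau+d)^{-k}f(M\tau).$$
As representatives one can take the matrices $\sigma_a\mat a{Nb}0d$ with $ad=n$, $(a,N)=1$ and $0\le b<d$, where $\sigma_a\in SL_2(\Z)$ is congruent to $\diag(a^{-1},a)$. Only $a=1$ contributes to the coefficient of $q$, and we get
\begin{equation}\label{a1}
a_1(f|T_n)=a_n(f),
\end{equation}
where $a_n$ denotes the coefficient of $q^n$. The correspondences $T_n$ parametrize isogenies with a prescribed matrix on the $N$-torsion, so they are defined over $\Q(\zeta_N)$. They act on $H_1(Y,V)$, sending an invariant cycle $\ga$ to $\sum_{M\in\Delta_n/\Gamma}M\ga$. Replacing each $M$ by its adjugate we obtain, for $h\in SL_2(\Z)$,
\begin{equation}\label{gen}
\sum_{n\ge1}(T_n\ga)(h,v)\,q^n=\sum_{a\in\Z/N}\Theta(\ga,\diag(a,1)h,v).
\end{equation}

In weight $3$ we will use the following result of Bhatt, Morrow and Scholze (\cite[Thm.~14.6]{BMS}), which holds for every $p$. Let $S$ be smooth and proper over the Witt ring $\mathsf W$ of a finite field of characteristic $p$. Assume that $H^2_{\rm crys}$ and $H^3_{\rm crys}$ of the special fiber are torsion free. Then $H^2_{\text{\'et}}(S_{\overline\Q_p},\Z_p)$ is a lattice in a crystalline representation, and under the comparison isomorphism $H^2_{\rm crys}=H^2_{\rm dR}(S/\mathsf W)$ is the $\mathsf W$-lattice attached to it by the Breuil--Kisin functor. By functoriality, a correspondence with rational coefficients on the generic fiber which preserves the \'etale lattice also preserves $H^2_{\rm dR}(S/\mathsf W)$.

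\begin{lem}\label{hecke}
Let $k=2$ and $f\in\MM_2$, or $k=3$ and $f\in\CS_3$. There exist finitely many $c_i\in\OO$, classes $\ga_i\in H_1(Y,V)$ and linear maps $\lambda_i:H_1(Y,V)\to\La$ such that
$$a_n(f)=\sum_ic_i\,\lambda_i(T_n\ga_i)\qquad\text{for all }n\ge1.$$
For $k=3$ they can be chosen so that $\lambda_i(T_n\ell)=0$ for all $n$ and all loops $\ell$.
\end{lem}

\begin{proof}
In each case we will define a free quotient $H$ of $H_1(Y,V)$ on which the $T_n$ act, and such that the forms under consideration are determined by their periods over $H$. Let $\mathbb T$ be the intersection of $\End_\La(H)$ with the $\Q$-span of the $T_n$. Then $f|t$ is well defined for $t\in\mathbb T$, and it suffices to prove that it has coefficients in $\OO$. Indeed, $\mathbb T$ is a direct summand of $\End_\La(H)$, so the map $t\mapsto a_1(f|t)$ then extends to a linear map $\End_\La(H)\to\OO$. Any such map has the form $t\mapsto\sum c_i\lambda_i(t\ga_i)$, and we conclude by \eqref{a1}.

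For $k=2$ take $H=H_1(Y,\La)$. The generalized Jacobian $J$ of $X$ with modulus $C$ is a semi-abelian scheme over $\OO$. Its first homology is $H_1(Y,\Z)$, and its module of invariant differentials is $H^0(X,\Omega^1(C))=\MM_2$. After multiplying $t$ by a power of $N$ we can assume that it preserves $H_1(Y,\Z)$. Some multiple $mt$, $m\ge1$, is an endomorphism of the generic fiber of $J$. It kills the $m$-torsion, so $t$ is itself such an endomorphism. Homomorphisms of semi-abelian schemes over a normal base extend from the generic fiber (\cite[Prop.~I.2.7]{FC}). Therefore $t$ preserves $\MM_2$.

For $k=3$ let $\pi:S\to X$ be the universal generalized elliptic curve and $S^\circ=\pi^{-1}(Y)$. The surface $S$ is smooth and proper over $\OO$, its singular fibers are $N$-gons, and $H^0(S,\Omega^2)=\CS_3$. The zero section and the components of the fibers span a sublattice of $H_2(S,\Z)$ whose discriminant is, up to sign, a power of $N$. Hence its orthogonal complement $H$ in $H_2(S,\La)/\text{torsion}$ is an orthogonal direct summand, and the projector onto $H$ is given by an algebraic cycle.

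The Leray spectral sequence identifies $H_1(Y,V)$ with the quotient of $H_2(S^\circ,\La)$ by the class of a fiber, a vector $v\in V$ corresponding to the period $v_1-v_2\tau$. Composing with the projector we get a map $H_1(Y,V)\to H$. It is surjective, because a class orthogonal to all components of the singular fibers comes from $S^\circ$. It kills the loops, because a loop gives a tube around a circle in the smooth part of a singular fiber, and this tube bounds in $S$. The isogenies $(\tau,z)\mapsto(M\tau,nz/(c\tau+d))$ lift $T_n$ to a finite correspondence on $S^\circ$. Its closure in $S\times S$, composed on both sides with the projector, induces $T_n$ on $H$ and on $2$-forms. Thus $t\in\mathbb T$ is induced by a correspondence with rational coefficients, defined over $\Q(\zeta_N)$, which preserves $H_2(S,\La)/\text{torsion}$.

We claim that the Hodge numbers of the fibers of $S$ over $\OO$ are constant. For $h^{0,i}$ this follows from $R^1\pi_*\OO_S=\om^{-1}$. A global $1$-form on such a fiber defines a section of $\om$ over $Y$ which is killed by the Kodaira--Spencer isomorphism. So the form is pulled back from $Y$, and restriction to the zero section shows that it comes from $X$. Thus $h^{1,0}$ is the genus of $X$. The other Hodge numbers are determined by Serre duality and by the constancy of $\chi(\Omega^1)$.

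It follows that over the completion $\mathsf W$ of $\OO$ at any prime all Hodge cohomology groups of $S$ are free. The Hodge spectral sequence degenerates, since it does so after inverting $p$. Therefore the de Rham cohomology is torsion free, and $\CS_3\otimes\mathsf W$ is saturated in $H^2_{\rm dR}(S/\mathsf W)$. The ring $\mathsf W$ is unramified over $\Z_p$, so by the theorem quoted above $t$ preserves $H^2_{\rm dR}(S/\mathsf W)$, and hence $\CS_3\otimes\mathsf W$. As this holds at every prime, $t$ preserves $\CS_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in\MM_2$ or $f\in\CS_3$, and apply Lemma \ref{hecke}. The Farey edges generate the Borel--Moore homology of $Y$ in degree one with coefficients in $V$. So by Poincar\'e duality each $\lambda_i$ is a finite sum of maps $\ga\mapsto\ga(h,v)$ with $h\in SL_2(\Z)$ and $v\in V$. For $k=3$ we are free to change $\ga_i$ by a rational combination of loops. Now \eqref{gen}, Proposition \ref{int}, \eqref{heat} and Lemma \ref{L}(a) give
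$$f=r+e\,w_0+\mathrm{const},\qquad r\in L_k,\quad e\in D^{k-2}.$$
The constant is zero because quasi-modular forms of different weights are linearly independent. Then $e=0$ because $w_0$ is not modular. Thus $\MM_2\subset L_2$ and $\CS_3\subset L_3$, and Lemma \ref{L} yields
$$\MM_2=E^2,\qquad\MM_2\subset D^2,\qquad\CS_3\subset E^3,\qquad\CS_3\subset D^3[1/6].$$

By Nakayama's lemma the remaining assertions can be checked over an algebraic closure of the residue field of each prime $\pp$ of $\OO$. Over this field let $\bar E\subset H^0(\om)$ be the span of the image of $E$; if $\pp\nmid6$ we can use $D$ instead. We know that $\bar E^2=H^0(\om^2)$. Since $\om^2=\Omega^1(C)$ is globally generated, $\bar E$ has no base points. Also $\bar E^3$ contains $H^0(\om^3(-C))$, which is the reduction of $\CS_3$ because $H^1(\om^3(-C))=0$.

To finish weight $3$ we must show that $\bar E\cdot H^0(\om^2)$ maps onto $H^0(C,\om^3)$. Suppose that a nonzero $\mu\in H^0(C,\om^{-1})$ annihilates the image under the residue pairing. The only relation among the residues of the elements of $H^0(\Omega^1(C))$ is that their sum vanishes. So $\mu e$ is a constant function on $C$ for every $e\in\bar E$. As $\bar E$ has no base points, one of these constants is nonzero, and the restriction of $\bar E$ to $C$ is one-dimensional. The same then holds for $\bar E^2=H^0(\om^2)$, whose restriction has dimension $\deg C-1\ge3$. This is a contradiction.

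Finally, a base point free pencil in $\bar E$ gives an exact sequence
$$0\to\om^{k-2}\to\om^{k-1}\oplus\om^{k-1}\to\om^k\to0.$$
For $k\ge4$ we have $H^1(\om^{k-2})=0$, so $H^0(\om^k)=\bar E\cdot H^0(\om^{k-1})$. The theorem follows by induction.
\end{proof}

\medskip
\noindent{\bf Remarks.} 1. The link between modular symbols and products of Eisenstein series is due to Borisov and Gunnells \cite{BG1}, \cite{BG2}; see also \cite{BCG}. For $\Gamma_1(N)$ and $k=2$, Branchereau \cite{Bra} considers the generating series of intersections with the Hecke translates of $I$. Using a theta lift he shows that edges give products of two series of weight one, while Stevens' modular caps \cite{St} give series of weight two. Proposition \ref{int}(a) is a version of this with full level structure and controlled denominators.

On $\Gamma_1(N)$ only the translates of $I$ occur, which explains why the products in \cite{BG1} miss the eigenforms with $L(f,1)=0$. On $\Gamma(N)$ the matrix $h$ in \eqref{gen} is arbitrary, so we obtain all matrix coefficients of the Hecke operators and no $L$-values intervene.

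\smallskip\noindent
2. The proof of Lemma \ref{hecke} for $k=2$ adapts the known argument for the saturation of the Hecke algebra in the endomorphism ring of the Jacobian at good primes (see \cite{ARS}). The theorem of \cite{BMS} is needed only in weight $3$. Indeed, $\om^2$ is normally generated by \cite{Mu2}, so $\MM_4=\MM_2^2$ and the induction can start at $k=4$.

\smallskip\noindent
3. Rustom \cite{Ru} proved that the $\La$-algebra of modular forms on $\Gamma_1(N)$, $N\ge5$, is generated in weights at most $3$. Barake, Franc, Mason and Nasserden \cite{BFMN} showed that the Eisenstein series of weight one of all $p$-power levels generate Serre's $p$-adic modular forms modulo $p$. In Theorem \ref{main} the level is fixed and invertible; we make no claim at the primes dividing $N$. The condition $k\ge2$ cannot be dropped as soon as $\Gamma(N)$ has a cusp form of weight one.

\section{Applications}

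Khuri-Makdisi deduced from his theorem that in characteristic zero the equations of $X(N)$ can be recovered from the torsion points of one elliptic curve (\cite[Thm.~5.5]{KM}). The forms $z_P$ are also used over finite fields and $p$-adic rings in Mascot's algorithm for modular Galois representations \cite{Ma}. Theorem \ref{main} guarantees that their pairwise products span all forms of weight two over these rings whenever $p\nmid6N$. It also gives a model of the curve in every characteristic prime to $N$.

\begin{cor}
Let $K$ be an algebraically closed field which is an $\OO$-algebra. The linear system $E\otimes K$ embeds $X_K$ into a projective space, and the homogeneous ideal of the image is generated in degrees $\le4$. If $\mathcal E$ is an elliptic curve over $K$ with $\operatorname{Aut}\mathcal E=\{\pm1\}$, then this ideal is generated by the forms of degree $\le4$ which vanish at the points given by the level structures on $\mathcal E$. If $6\ne0$ in $K$, the same holds with the $z_P$ as coordinates.
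\end{cor}

\begin{proof}
The quadrics cut out the complete linear system of $\om^2$, which is very ample since $\deg C\ge4$. So the map is a closed embedding. Let $\mathcal I$ be the ideal sheaf of the image. Theorem \ref{main} gives $H^1(\mathcal I(3))=0$. Since $H^1(X_K,\om^2)=0$, we also have $H^i(\mathcal I(4-i))=0$ for $i\ge2$. Thus $\mathcal I$ is $4$-regular, and the ideal is generated in degrees $\le4$ (\cite[Lecture 14]{Mu1}).

The level structures on $\mathcal E$ give $|SL_2(\Z/N)|/2=12\deg\om$ distinct points of $X_K$. A section of $\om^d$ with $d\le4$ which vanishes at all of them is zero.
\end{proof}

The series $G_{a,b}$ have rational coefficients, so the theorem can also be read as a statement about divisor sums.

\begin{cor}
Let $f$ be a form of weight $2$ on $\Gamma(N)$ with coefficients in $\Z[1/N]$. Then there is a function $\Phi:(\Z/N)^4\to\Z[1/N]$ such that
$$f=\sum_{a,b,c,d}\Phi(a,b,c,d)\,G_{a,b}\,G_{c,d}.$$
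In particular, this holds for $f=\sum a_nq^n$, where $\sum a_nn^{-s}$ is the $L$-series of an elliptic curve over $\Q$ whose conductor divides $N^2$.
\end{cor}

\begin{proof}
The inclusion $\MM_2\subset D^2$ gives such a formula with $\Phi$ taking values in $\OO$. We apply to all coefficients a $\La$-linear map $\OO\to\La$ sending $1$ to $1$. For the last assertion, the modularity theorem shows that $f(N\tau)$ is a form on $\Gamma_0(N^2)$, so $f$ is a form on $\Gamma(N)$.
\end{proof}

\end{document}
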